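\documentclass[a4paper,11pt,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\supp}{\mathop{\rm supp}\nolimits}
\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\renewcommand{\Im}{\mathop{\rm Im}\nolimits}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
{\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation*}{Notation}
}

\begin{document}

\par\noindent{\LARGE\bf
Real analytic solutions of linear partial\\ differential equations and geometry of domains\par}

\vspace{8mm}\par\noindent\hspace*{5mm}\parbox{0.92\textwidth}{\small
A linear partial differential equation with constant coefficients and a real analytic right hand side
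has real analytic solutions near each point but may have none on a given open set.
For three independent variables we determine all pairs of an operator and an open set for which global real analytic solutions always exist.
In any dimension we do the same for the operators whose characteristic variety has only smooth branches at its nonzero real points,
in particular, for all operators of principal type.
Neither the open set nor the lower order terms are restricted.
The only obstruction contributed by the set is a rectangle with a punctured side parallel to a bicharacteristic.
}\par\vspace{6mm}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}\label{sec:intro}

Consider a linear partial differential equation
\begin{equation}\label{eq:main}
P(D)u\equiv\sum_{|\alpha|\leqslant m}c_\alpha D^\alpha u=f,\qquad D=-i\p,
\end{equation}
of order $m\geqslant1$ with constant complex coefficients on an open set $\Omega\subseteq\R^n$, $n\geqslant2$, and let $P_m$ be the principal part of~$P$.
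If $f$ is real analytic, then the Cauchy--Kovalevskaya theorem provides real analytic solutions near each point of~$\Omega$.
The global theory for smooth functions is also standard.
By Malgrange's theorem, $P(D)$ maps ${\rm C}^\infty(\Omega)$ onto itself if and only if $\Omega$ is \emph{$P$-convex for supports},
i.e., for each compact $K\subset\Omega$ there is a compact $K'\subset\Omega$ such that
\[
\phi\in\mathcal E'(\Omega),\quad \supp P(-D)\phi\subseteq K\quad\Longrightarrow\quad\supp\phi\subseteq K'.
\]
All convex sets have this property.
See \cite[Sections~10.6 and~10.8]{H2}, and \cite{CK,Kalmes} for accounts of its geometric meaning for particular operators.

The global theory in the space ${\rm C}^\omega(\Omega)$ of real analytic functions is different.
De Giorgi and Cattabriga~\cite{DGC} proved that
\begin{equation}\label{eq:surj}
P(D)\,{\rm C}^\omega(\Omega)={\rm C}^\omega(\Omega)
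\end{equation}
for $\Omega=\R^2$ and every~$P$, whereas Piccinini~\cite{Pic} showed that \eqref{eq:surj} fails for $\p_1+i\p_2$ on~$\R^3$.
This raised the problem of describing the pairs $(P,\Omega)$ that satisfy~\eqref{eq:surj}.
For convex~$\Omega$, H\"ormander~\cite{H73} solved it by means of a Phragm\'en--Lindel\"of condition on the characteristic variety $V=\{\zeta\in\mathbb C^n\mid P_m(\zeta)=0\}$; see also~\cite{BMT}.
The answer is also known in the plane, cf.~\cite{Kawai,Zam}.
For nonconvex sets in higher dimensions, Kawai~\cite{Kawai} and Kaneko~\cite{Kan85,Kan87} gave sufficient conditions,
which require that suitable bicharacteristic half-lines or propagation cones issuing from~$\p\Omega$ miss~$\Omega$.
Langenbruch~\cite{L1} characterized~\eqref{eq:surj} for every~$\Omega$ through solvability on relatively compact subsets
and the existence of shifted hyperfunction fundamental solutions that are real analytic on such subsets.
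This leaves the question of which sets admit these fundamental solutions.
To our knowledge, a necessary and sufficient geometric condition on an arbitrary open set has not been available for $n\geqslant3$, even for the wave operator.

In this paper we solve the problem for $n=3$, for all $P$ and all nonempty~$\Omega$.
The equality~\eqref{eq:surj} holds if and only if every branch of~$V$ at a nonzero real point is smooth and real,
and the distance to~$\p\Omega$ satisfies the minimum principle on every bicharacteristic segment in~$\Omega$.
In particular, the lower order terms of~$P$ play no role.
The same criterion holds in every dimension when the branches of~$V$ at nonzero real points are smooth.
They may be multiple, and they may cross or touch each other.
Operators with a singular branch in dimension $n\geqslant4$ are not covered.

The approach comes from the work of Boyko, Kunzinger and Popovych~\cite{BKP} on ordinary differential equations with a parameter.
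They show that a planar domain that meets a line of integration in a disconnected set contains a rectangle with a punctured side.
They then rule out solutions by a right hand side that is singular at the puncture,
comparing its integrals over segments approaching that side with the values of a solution at their ends \cite[Lemma~2.5, Theorems~4.3 and~4.4]{BKP}.
We apply this argument at high frequencies, where \eqref{eq:main} resembles a family of ordinary differential equations along bicharacteristics.
The quantity that degenerates at the puncture is now the radius of analyticity.
When there is no such rectangle, we integrate wave packets (cf.~\cite{CF}) along bicharacteristics towards the boundary.
The idea of sending singularities outwards is Kawai's, and the passage from compact subsets to~$\Omega$ uses the method of \cite{BV,FW},
which was brought to this problem in~\cite{L1}.
Lower order terms and crossings of branches are handled by inverting a power of~$P_m$ that grows with the frequency.

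\begin{notation*}
We set $d(x):=\mathop{\rm dist}(x,\R^n\setminus\Omega)$, with $d=\infty$ if $\Omega=\R^n$, and
\[
w(x):=\max\{|x|,1/d(x)\},\qquad K_a:=\{x\in\R^n\mid w(x)\leqslant a\},\quad a>0.
\]
The function $w\colon\R^n\to[0,\infty]$ is continuous, and the compact sets~$K_a$ exhaust~$\Omega$.
By $H(a,r)$ we denote the Banach space of bounded holomorphic functions on the open $r$-neighborhood of~$K_a$ in~$\mathbb C^n$,
with the supremum norm $\|\cdot\|_{a,r}$.
Its elements are identified with their germs on~$K_a$.
We write $F\in L^2\cap H(a,r)$ if $F\in L^2(\R^n)$ agrees with an element of $H(a,r)$ on the real $r$-neighborhood of~$K_a$.
The space of germs on~$K_a$ of real analytic solutions of $P(D)h=0$ is denoted by~$X_a$.

The symbol $\|\cdot\|$ stands for the norm of $L^2(\R^n)$ and for the operator norm on this space, $\mathbf 1_Z$ is the indicator function of~$Z$,
and $\zeta^2:=\zeta_1^2+\dots+\zeta_n^2$.
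The spectrum of a function is the support of its Fourier transform.
The parameters $\lambda$ and~$\Lambda$ run through $1,2,4,8,\dots$.
A bound $e^{o(\lambda)}$ means $O(e^{\varepsilon\lambda})$ for every $\varepsilon>0$,
and \emph{exponentially small} means $O(e^{-c\lambda})$ for some $c>0$.
Constants~$C$ never depend on $\lambda$ or~$\Lambda$.
\end{notation*}

The paper is organized as follows.
Section~\ref{sec:Simple} introduces the geometric condition, and Section~\ref{sec:Freq} expresses real analyticity through exponential decay of frequency components.
For operators with real smooth branches, the necessity of the condition is proved in Section~\ref{sec:Nonexistence} and its sufficiency in Section~\ref{sec:Existence}.
In Section~\ref{sec:Three} we combine this with theorems of H\"ormander and Langenbruch to treat all operators in three variables.
Appendix~\ref{sec:ML} contains the limiting procedure needed in Section~\ref{sec:Existence}.

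\section{Sets simple along a direction}\label{sec:Simple}

\begin{definition}\label{def:Simple}
An open set $\Omega\subseteq\R^n$ is \emph{simple along} a vector $b\in\R^n\setminus\{0\}$
if on every compact segment contained in~$\Omega$ and parallel to~$b$ the function~$d$ attains its minimum at an endpoint.
\end{definition}

This is the minimum principle of \cite[Section~10.8]{H2} for lines parallel to~$b$.
Its failure is a strict inequality, which survives small displacements of the segment.
Hence the vectors along which $\Omega$ is not simple form an open set.

\begin{lemma}\label{lem:Rectangle}
An open set~$\Omega$ is not simple along~$b$ if and only if
there are a point $y\notin\Omega$, a nonzero vector $\nu\perp b$ and numbers $s_-<0<s_+$ such that
\begin{equation}\label{eq:Rectangle}
y+s_\pm b\in\Omega,\qquad y+t\nu+sb\in\Omega\quad\mbox{for}\quad 0<t\leqslant1,\ \ s_-\leqslant s\leqslant s_+.
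\end{equation}
\end{lemma}

\begin{proof}
If \eqref{eq:Rectangle} holds, then $d(y+t\nu)\to0$ as $t\to0$, while $d(y+t\nu+s_\pm b)$ have positive limits.
Thus $\Omega$ is not simple along~$b$.

Conversely, let $I\subset\Omega$ be a segment parallel to~$b$ on which $d$ has its minimum at a point~$z$ and is strictly larger at both endpoints.
Take $y\notin\Omega$ with $|z-y|=d(z)$ and set $\nu:=z-y$.
The point of~$I$ nearest to~$y$ is~$z$, so that $\nu\perp b$.
The translate $I-(1-t)\nu$ lies in~$\Omega$ for $0<t\leqslant1$, and its endpoints lie in~$\Omega$ for $t=0$ as well.
\end{proof}

\begin{remark}
By \cite[Lemma~2.5]{BKP} and Lemma~\ref{lem:Rectangle}, a connected open subset of the plane is simple along~$b$
if and only if each line parallel to~$b$ meets it in a connected set.
For $n\geqslant3$ simplicity is weaker than this property; see Example~\ref{ex:Helix}.
\end{remark}

In a simple set, each point can be moved outwards along~$b$ or along~$-b$.

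\begin{lemma}\label{lem:Exit}
Let $M>0$.
There is a Borel function $T(y,b)$, defined for $y\in\R^n$ and for the vectors~$b$ with $|b|\geqslant1$ along which $\Omega$ is simple, such that
\[
|T|\leqslant2M,\qquad w(y+Tb)\geqslant M,\qquad w(y+tb)\geqslant w(y)\quad\mbox{for all $t$ between $0$ and $T$}.
\]
\end{lemma}

\begin{proof}
If $w(y)\geqslant M$, set $T:=0$.
Otherwise let $T_-<0<T_+$ be the values of~$t$ nearest to zero with $w(y+tb)=M$.
They are semi-continuous in $(y,b)$, and $|T_\pm|\leqslant2M$.
On every subinterval of $[T_-,T_+]$, both $|y+tb|$ and $1/d(y+tb)$ are maximal at an endpoint, and hence so is $w(y+tb)$.
Therefore $w(y+tb)$ cannot drop below~$w(y)$ on both sides of $t=0$.
We take $T:=T_+$ if it does not do so on $[0,T_+]$, which is a Borel condition, and $T:=T_-$ otherwise.
\end{proof}

\section{Frequency decompositions of real analytic functions}\label{sec:Freq}

We need cutoffs in frequency whose kernels are exponentially small at every positive distance from the origin.
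They are a variant of the Ehrenpreis cutoffs, cf.\ \cite[Sections~1.3, 1.4 and~8.4]{H1}.

\begin{definition}\label{def:Symbol}
A family $(g_\lambda)$ in $L^\infty(\R^n)$ is a \emph{symbol} if for some~$C$ we have $\supp g_\lambda\subseteq\{|\xi|\leqslant C\lambda\}$ and, uniformly in~$k$,
\[
\|\p_j^kg_\lambda\|_{L^\infty}\leqslant e^{o(\lambda)}(Ck/\lambda)^{k/2},\qquad 0\leqslant k\leqslant\lambda/C,\quad j=1,\dots,n.
\]
\end{definition}

By the Leibniz rule, sums and products of symbols are symbols.

\begin{lemma}\label{lem:Symbols}
1. For each $\rho>0$ there are even probability densities~$\beta_\lambda$ supported in $\{|\xi|\leqslant\rho\lambda\}$
such that $\chi^Z_\lambda:=\mathbf 1_{\lambda Z}*\beta_\lambda$ is a symbol for every bounded Borel set $Z\subset\R^n$.

2. If $g_\lambda$ is a symbol, $\rho>0$, and $F_\lambda$ is holomorphic in the complex $\rho\lambda$-neighborhood of $\supp g_\lambda$ with
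$|F_\lambda(\zeta)|\leqslant\exp\big(o(\lambda)+C|\Im\zeta|^2/\lambda\big)$, then $g_\lambda F_\lambda$ is a symbol.

3. For large~$\lambda$, the inverse Fourier transform of a symbol satisfies
\[
|\check g_\lambda(x)|\leqslant e^{o(\lambda)}(1+|x|)^{-n-1},\qquad x\in\R^n.
\]
For $|x|\geqslant\delta>0$ the factor $e^{o(\lambda)}$ can be replaced by $O(e^{-c\lambda})$,
where $c>0$ depends only on $\delta$, $n$ and the constant in Definition~\ref{def:Symbol}.

The conclusions are uniform in any additional parameters in which the hypotheses are uniform.
\end{lemma}

\begin{proof}
1. Convolve the uniform probability densities on the intervals $[-\ell_j,\ell_j]$, where $\ell_j:=\rho\sqrt{\lambda/(4nj)}$, $j=1,\dots,\lambda$.
Then $\sum_j\ell_j\leqslant\rho\lambda/\sqrt n$, and for $k\leqslant\lambda$ the $k$th derivative of the convolution is a measure of mass at most
$(\ell_1\cdots\ell_k)^{-1}\leqslant\big(4nk/(\rho^2\lambda)\big)^{k/2}$.
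Let $\beta_\lambda$ be the tensor product of $n$ copies of this convolution.

2. For $k\leqslant\rho^2\lambda/4$, the Cauchy inequalities on disks of radius $\sqrt{k\lambda}$ give
$|\p_j^kF_\lambda|\leqslant e^{o(\lambda)+Ck}(k/\lambda)^{k/2}$ on $\supp g_\lambda$.
Now use the Leibniz rule.

3. Integration by parts gives $|\check g_\lambda(x)|\leqslant e^{o(\lambda)}(nCk/\lambda)^{k/2}|x|^{-k}$ for $0\leqslant k\leqslant\lambda/C$.
For $|x|\leqslant\delta$ take $k=0$.
For $|x|\geqslant\delta$ take $k=\lfloor\varepsilon\lambda\rfloor$, where $0<\varepsilon\leqslant1/C$ and $nC\varepsilon\leqslant\delta^2/4$,
to obtain the bound $e^{o(\lambda)}2^{-k}(\delta/|x|)^k$.
\end{proof}

Let $\Phi_\lambda:=\chi_\lambda^Z$ with $Z=\{|\xi|\leqslant3/2\}$ and $\rho=1/2$, and let $\Theta_\lambda:=\Phi_{2\lambda}-\Phi_\lambda$.
These symbols are even, $\Phi_\lambda=1$ for $|\xi|\leqslant\lambda$, $\Phi_\lambda=0$ for $|\xi|\geqslant2\lambda$,
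and $\Theta_\lambda$ is supported in $\{\lambda\leqslant|\xi|\leqslant4\lambda\}$.
Each $F\in L^2$ has the expansion $F=\Phi_1(D)F+\sum_\lambda\Theta_\lambda(D)F$.

\begin{lemma}\label{lem:Decay}
1. For each $R>0$ there are $c,C>0$ with the following property.
If $\|F\|\leqslant1$ and $F$ extends from the real ball $|x-x_0|<R$ to a holomorphic function bounded by one on the complex ball $|z-x_0|<R$,
then $|\Theta_\lambda(D)F(x_0)|\leqslant Ce^{-c\lambda}$.

2. For any $c,\delta>0$ there is $r>0$ with the following property.
If $v_\lambda$ has spectrum in $\{|\xi|\leqslant8\lambda\}$, $\|v_\lambda\|\leqslant e^{o(\lambda)}$,
and the $L^2$-norm of~$v_\lambda$ on the real ball $|x-x_0|<\delta$ is $O(e^{-c\lambda})$,
then $v_\lambda=O(e^{-r\lambda})$ on the complex ball $|z-x_0|<r$.
The last bound depends only on the assumed ones.
\end{lemma}

\begin{proof}
1. Take cutoffs $0\leqslant\chi_k\leqslant1$ supported in $|x-x_0|<R/2$, equal to one for $|x-x_0|\leqslant R/4$,
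with $|\p^\alpha\chi_k|\leqslant(Ck)^{|\alpha|}$ for $|\alpha|\leqslant k$ \cite[Theorem~1.4.2]{H1}.
The Cauchy inequalities give $|\widehat{\chi_kF}(\xi)|\leqslant C(C_1k/|\xi|)^k$.
For $k=\lfloor\lambda/(eC_1)\rfloor$ this is at most $Ce^{-k}$ on $\supp\Theta_\lambda$.
The contribution of $(1-\chi_k)F$ is exponentially small by Lemma~\ref{lem:Symbols}.

2. Since $v_\lambda=\check\Phi_{8\lambda}*v_\lambda$, Lemma~\ref{lem:Symbols} gives $v_\lambda=O(e^{-c'\lambda})$ on the real ball $|x-x_0|<\delta/2$,
where $c'>0$ is determined by $c$ and~$\delta$.
Moreover, $|v_\lambda(z)|\leqslant e^{o(\lambda)+8\lambda|\Im z|}$ on~$\mathbb C^n$.
For real~$x$ with $|x-x_0|<\delta/4$ and a real unit vector~$\omega$,
apply the two-constants theorem to $v_\lambda(x+t\omega)$ on the half-disk $|t|<\delta/4$, $\Im t>0$.
The claim follows because the harmonic measure of the semicircle at $t=is$ tends to zero with~$s$.
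\end{proof}

\section{Nonexistence of real analytic solutions on non-simple sets}\label{sec:Nonexistence}

An equation may be solvable for all smooth right hand sides and still fail to satisfy~\eqref{eq:surj} because of the shape of the domain.

\begin{example}\label{ex:Wave}
Consider the wave equation outside a cylinder,
\[
\p_3^2u-\p_1^2u-\p_2^2u=f\quad\mbox{on}\quad\Omega=\{x\in\R^3\mid x_1^2+x_2^2>1\}.
\]
The cylinders $x_1^2+x_2^2={\rm const}$ are noncharacteristic.
By Holmgren's theorem, for $\phi\in\mathcal E'(\Omega)$ the function $x_1^2+x_2^2$ has the same minimum on $\supp\phi$ and on $\supp P(-D)\phi$.
These sets also have the same convex hull.
Hence $\Omega$ is $P$-convex for supports, and smooth solutions exist for every smooth~$f$.
However, the rectangle $\{(1+t,s,s)\mid 0\leqslant t\leqslant1,\ |s|\leqslant1\}$ lies in~$\Omega$ except for the point $(1,0,0)$,
and its punctured side is a light ray.
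By Theorem~\ref{thm:Nonexistence} below, there is a real analytic~$f$ for which \emph{none of the solutions is real analytic}.
\end{example}

\begin{definition}\label{def:Branches}
The polynomial~$P$ has \emph{real smooth branches} if in a complex neighborhood of each $\xi\in\R^n\setminus\{0\}$ there is a factorization
\begin{equation}\label{eq:Factorization}
P_m=p_0\,p_1\cdots p_l,\qquad l\geqslant0,
\end{equation}
into holomorphic functions, where $p_0$ has no zeros and, for $j\geqslant1$,
the function~$p_j$ is real at real points, $p_j(\xi)=0$ and $\nabla p_j(\xi)\ne0$.
Factors may be repeated.
The nonzero real multiples of the vectors $\nabla p_j(\xi)$, $j\geqslant1$, are the \emph{bicharacteristic directions} of~$P$.
\end{definition}

Operators of real principal type, their products, and all lower order perturbations of such products have real smooth branches.

\begin{theorem}\label{thm:Nonexistence}
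Let $P$ have real smooth branches.
If an open set~$\Omega$ is not simple along some bicharacteristic direction of~$P$,
then there are a point $y\in\p\Omega$ and a bounded function $f\in{\rm C}^\omega(\R^n\setminus\{y\})$
such that the equation $P(D)u=f$ has no solution in ${\rm C}^\omega(\Omega)$.
\end{theorem}

\begin{proof}
Let $\Omega$ be non-simple along $b=\nabla p_1(\xi)$.
This remains true if we move~$\xi$ slightly within the real hypersurface $p_1=0$.
A factor~$p_j$ that vanishes on an open part of this hypersurface vanishes on its complexification.
We can therefore assume that $V=\{p_1=0\}$ near~$\xi$.
We rotate the coordinates $x=(x',x_n)$ to make $b$ parallel to the $x_n$-axis.
Near~$\xi$ the variety~$V$ is then a graph $\zeta_n=\sigma(\zeta')$, where $\sigma$ is holomorphic, real at real points, and $\nabla\sigma(\xi')=0$.
Since $V$ is a cone, we have $\xi_n=0$, and we can normalize $|\xi'|=3$.

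We place the puncture~$y$ from Lemma~\ref{lem:Rectangle} at the origin.
Thus there are $s_-<0<s_+$ and points $y_k=(y_k',0)\to0$ with $\{y_k'\}\times[s_-,s_+]\subset\Omega$ and $(0,s_\pm)\in\Omega$.
Choose a closed ball $B\subset\R^{n-1}$ centered at zero and a compact neighborhood~$J$ of $\{s_-,s_+\}$ with $B\times J\subset\Omega$.
Let $\chi(x_n)$ be a smooth function equal to one on $[s_-,s_+]$ and supported in $[s_-,s_+]\cup J$.
After discarding finitely many~$k$, we can choose $0<\delta_k<\min|s_\pm|$
and smooth functions $0\leqslant\chi_k(x')\leqslant1$ supported in $\frac12B$ and equal to one for $|x'-y_k'|\leqslant\delta_k$, such that $\supp\chi_k\times\supp\chi\subset\Omega$.

\medskip\par\noindent
1.\ \emph{Solutions of the adjoint equation concentrated near a segment.}
For a small $\rho'>0$ and all complex~$\omega$ near~$\xi'$, the only zero of $P_m(\omega,\cdot)$ in the disk $|\tau|\leqslant\rho'$ is~$\sigma(\omega)$,
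and its multiplicity $l\geqslant1$ is constant.
Fix a small $\rho\leqslant1/3$.
Since $\lambda^{-m}P(\lambda\,\cdot)\to P_m$, Rouch\'e's theorem shows that for large~$\lambda$ and complex~$\eta$ with $|\eta-\lambda\xi'|\leqslant4\rho\lambda$,
the polynomial $P(\eta,\cdot)$ has exactly $l$ zeros $\tau_j(\eta)$ in the disk $|\tau|<\rho'\lambda$, and that $\tau_j(\eta)=\lambda\sigma(\eta/\lambda)+o(\lambda)$ uniformly.
In particular,
\begin{equation}\label{eq:Roots}
|\Im\tau_j(\eta)|\leqslant o(\lambda)+C|\Im\eta|\,|\eta-\lambda\xi'|/\lambda.
\end{equation}
Let $\psi_\lambda\geqslant0$ be a symbol on~$\R^{n-1}$ that equals one for $|\eta-\lambda\xi'|\leqslant\rho\lambda$ and vanishes for $|\eta-\lambda\xi'|\geqslant3\rho\lambda$.
For $0<\gamma\leqslant1$ and large~$\lambda$ set
\[
v_{\gamma,\lambda}(x):=\int_{\R^{n-1}}\psi_\lambda(\eta)\,e^{-(\eta-\lambda\xi')^2/(2\lambda)}\sum_{j=1}^le^{\gamma(\zeta^j)^2/\lambda-ix\cdot\zeta^j}\,{\rm d}\eta,
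\qquad\zeta^j:=(\eta,\tau_j(\eta)).
\]
Then $P(-D)v_{\gamma,\lambda}=0$.
Choose~$C_0$ with $|\zeta^j|^2\leqslant C_0\lambda^2$.
By~\eqref{eq:Roots},
\begin{equation}\label{eq:Beam1}
|\p^\alpha v_{\gamma,\lambda}(x)|\leqslant\exp\big(C_0\gamma\lambda+o(\lambda)(1+|x_n|)\big),\qquad x\in\R^n,\quad|\alpha|\leqslant m.
\end{equation}
The sum over~$j$ is holomorphic in~$\eta$, being symmetric in the zeros.
For $x_n\in\supp\chi$, the Gaussian factor absorbs the last term of~\eqref{eq:Roots} up to $C|\Im\eta|^2/\lambda$.
Hence $e^{-C_0\gamma\lambda}\p^\alpha v_{\gamma,\lambda}(\cdot,x_n)$ is the Fourier transform of a symbol, uniformly in $\gamma$ and~$x_n$.
Lemma~\ref{lem:Symbols} provides numbers $c_k\in(0,1/k)$, independent of~$\gamma$, such that
\begin{equation}\label{eq:Beam2}
|\p^\alpha v_{\gamma,\lambda}(x)|\leqslant C_ke^{(C_0\gamma-c_k)\lambda}(1+|x'|)^{-n},\qquad|x'|\geqslant\delta_k,\quad x_n\in\supp\chi,\quad|\alpha|\leqslant m.
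\end{equation}
Fix $\gamma_k\in(0,1]$ with $C_0\gamma_k\leqslant c_k/2$ and $8C_0\gamma_k^2<\delta_k^2$, and define
\[
v_{k,\lambda}(x):=v_{\gamma_k,\lambda}(x-y_k),\qquad
L_{k,\lambda}f:=e^{c_k\lambda/2}\int f\,\chi_k\,\chi\,v_{k,\lambda}\,{\rm d}x.
\]

\par\noindent
2.\ \emph{If $f=P(D)u$ with $u\in{\rm C}^\omega(\Omega)$, then $\sup_\lambda|L_{k,\lambda}f|<\infty$ for all large~$k$.}
The function $\tilde v:=P(-D)(\chi v_{k,\lambda})$ vanishes for $x_n\notin J$.
Integration by parts and~\eqref{eq:Beam2} give
\[
\int f\chi_k\chi v_{k,\lambda}\,{\rm d}x=\int u\chi_k\tilde v\,{\rm d}x+O(e^{-c_k\lambda/2})
=\int_J\int_{\R^{n-1}}(\mathbf 1_Bu)\,\tilde v\,{\rm d}x'\,{\rm d}x_n+O(e^{-c_k\lambda/2}).
\]
The spectrum of $\tilde v(\cdot,x_n)$ lies in $\{2\lambda\leqslant|\eta|\leqslant4\lambda\}$.
We can thus replace $\mathbf 1_Bu$ by $(\Theta_\lambda+\Theta_{2\lambda})(D')(\mathbf 1_Bu)$, where the cutoffs are those of~$\R^{n-1}$.
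This function is bounded in $L^2(\R^{n-1})$.
By Lemma~\ref{lem:Decay} it is $O(e^{-c\lambda})$ on $\frac12B\times J$, where $c>0$ depends on~$u$ but not on~$k$.
Using \eqref{eq:Beam1} on $\frac12B$ and \eqref{eq:Beam2} outside it, we find that the last integral is $O(e^{-c_k\lambda/2})$ as soon as $1/k<c$.

\medskip\par\noindent
3.\ \emph{Choice of the right hand side.}
The open set
\[
U:=\big\{z\in\mathbb C^n\ \big|\ |\Im z|^2<\inf\nolimits_k\big(|\Re z-y_k|^2+\gamma_kc_k\big)\big\}
\]
contains $\R^n\setminus\{0\}$, and each $L_{k,\lambda}$ is a continuous functional on the Banach space $H^\infty(U)$ of bounded holomorphic functions on~$U$.
The Gaussian
\[
f_{k,\lambda}(z):=\big(\lambda/(4\pi\gamma_k)\big)^{n/2}\exp\big(-\lambda(z-y_k)^2/(4\gamma_k)\big)
\]
has norm $O(\lambda^{n/2}e^{c_k\lambda/4})$ in this space.
As $\int f_{k,\lambda}(x)e^{-i(x-y_k)\cdot\zeta}\,{\rm d}x=e^{-\gamma_k\zeta^2/\lambda}$, we have
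\[
\int_{\R^n}f_{k,\lambda}v_{k,\lambda}\,{\rm d}x=l\int_{\R^{n-1}}\psi_\lambda(\eta)\,e^{-(\eta-\lambda\xi')^2/(2\lambda)}\,{\rm d}\eta\to+\infty\quad\mbox{as}\quad\lambda\to\infty.
\]
Inserting the factor $\chi_k\chi$ changes the integrand only where $|x-y_k|\geqslant\delta_k$.
By~\eqref{eq:Beam1} and the inequality $C_0\gamma_k<\delta_k^2/(8\gamma_k)$, the change in the integral tends to zero.
Hence $|L_{k,\lambda}f_{k,\lambda}|\geqslant e^{c_k\lambda/2}$ for large~$\lambda$, and for each~$k$ the norms of the functionals $L_{k,\lambda}$ are unbounded.
By the Banach--Steinhaus and Baire theorems, some $f\in H^\infty(U)$ satisfies $\sup_\lambda|L_{k,\lambda}f|=\infty$ for all~$k$.
In view of step~2, this~$f$ is as required.
\end{proof}

\section{Existence of real analytic solutions on simple sets}\label{sec:Existence}

A bicharacteristic that leaves a simple set may return to it.
Its singularities then have to be cut off before they return.

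\begin{example}\label{ex:Helix}
Let $P_m=\xi_3^m$, so that the bicharacteristics are vertical, and let
\[
\Omega=\{(r\cos\theta,r\sin\theta,x_3)\mid 1<r<2,\ \theta\in\R,\ |x_3-\theta|<1\}.
\]
Here $\theta$ is a continuous function on~$\Omega$ that is constant on vertical segments.
In a configuration~\eqref{eq:Rectangle} with vertical~$b$ it would take the same value at $y+s_-b$ and $y+s_+b$, which forces $y\in\Omega$.
Thus $\Omega$ is simple along the vertical direction, although both vertical half-lines from any boundary point with $1<r<2$ meet~$\Omega$ in infinitely many intervals.
\end{example}

\begin{theorem}\label{thm:Main}
Let $P$ have real smooth branches.
For any open set $\Omega\subseteq\R^n$, the following are equivalent:
\begin{itemize}\itemsep=0ex
\item[{\rm({\it i})}] The equation $P(D)u=f$ has a solution in ${\rm C}^\omega(\Omega)$ for each $f\in{\rm C}^\omega(\Omega)$.
\item[{\rm({\it ii})}] The set $\Omega$ is simple along every bicharacteristic direction of~$P$.
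\end{itemize}
\end{theorem}

The implication ({\it i})${}\Rightarrow{}$({\it ii}) is contained in Theorem~\ref{thm:Nonexistence}.
The converse requires five lemmas, in which we assume~({\it ii}).

\begin{definition}
Fix $M>0$.
A family $(A_\lambda)$ of operators on $L^2(\R^n)$ with $\|A_\lambda\|\leqslant e^{o(\lambda)}$ is called
\begin{itemize}\itemsep=0ex
\item \emph{outgoing} if $\|\mathbf 1_{K_a}A_\lambda(1-\mathbf 1_{K_{a'}})\|$ is exponentially small whenever $a<a'<M$;
\item \emph{residual} if $\|\mathbf 1_{K_a}A_\lambda\|$ is exponentially small whenever $a<M$.
\end{itemize}
\end{definition}

Inserting $\mathbf 1_{K_{a''}}+(1-\mathbf 1_{K_{a''}})$ with an intermediate level~$a''$ between two factors,
we see that the outgoing families form an algebra and that the residual ones form a two-sided ideal in it.
Congruence modulo this ideal is denoted by~$\equiv$.
By Lemma~\ref{lem:Symbols}, the family $g_\lambda(D)$ is outgoing for any symbol~$g_\lambda$.

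\begin{lemma}\label{lem:Parametrix}
For each $M>0$ there is an outgoing family $(E_\lambda)$ such that the functions in the range of~$E_\lambda$ have spectra in $\{|\xi|\leqslant6\lambda\}$ and the family
$S_\lambda:=\Theta_\lambda(D)-P(D)E_\lambda\Theta_\lambda(D)$ is residual.
\end{lemma}

\begin{proof}
Only large~$\lambda$ matter, and for the others we set $E_\lambda:=0$.
For a ball~$W$, let $W_k$ be the concentric ball with $k$ times its radius.
Each point of $\Sigma:=\{1/2\leqslant|\xi|\leqslant5\}$ is the center of a real ball~$W$
such that \eqref{eq:Factorization} holds near the closed complex ball corresponding to~$W_6$.
Using the implicit function theorem, changing~$p_0$ and shrinking~$W$,
we arrange that each $p_j$, $j\geqslant1$, is the difference of one coordinate and a function of the others.
Then $|\nabla p_j|\geqslant1$, and the value of $\nabla p_j$ at any point of~$W_5$ equals its value at a nearby real zero of~$p_j$.
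It is therefore a bicharacteristic direction.

Partition~$\Sigma$ into finitely many Borel sets~$Z$, each contained in such a ball~$W$,
and take $\rho\leqslant1/2$ in Lemma~\ref{lem:Symbols} less than all their radii.
The symbols $\chi^Z_\lambda$ add up to one on $\supp\Theta_\lambda$.
So it suffices to find, for each~$Z$, an outgoing family with the required spectra and with $P(D)E_\lambda\equiv\chi^Z_\lambda(D)$.
The symbol $\Psi_\lambda:=\chi_\lambda^{W_3}$ is supported in $\lambda W_4$ and equals one on $\lambda W_2\supset\supp\chi^Z_\lambda$.
Set $N:=\lceil\lambda/\log\lambda\rceil$.
For every fixed $C\geqslant1$,
\begin{equation}\label{eq:N}
C^N\leqslant e^{o(\lambda)},\qquad
\sum_{k=0}^N\frac{(C\lambda)^k}{k!}\leqslant\Big(\frac{eC\lambda}N\Big)^N\leqslant e^{o(\lambda)},\qquad
\Big(\frac C\lambda\Big)^N\leqslant e^{-\lambda+o(\lambda)}.
\end{equation}

\par\noindent
1.\ \emph{Inversion of the $N$th power of one factor.}
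Fix $j\geqslant1$ and write $q(\zeta):=\lambda p_j(\zeta/\lambda)$.
For $y\in\R^n$ and $\eta\in\lambda W_5$ set $b:=\nabla q(\eta)$, take $T=T(y,b)$ from Lemma~\ref{lem:Exit}, and consider the wave packet
\[
\varphi_{y,\eta}(x):=(\lambda/\pi)^{n/4}e^{i\eta\cdot(x-y)-\lambda|x-y|^2/2}.
\]
With $(\cdot,\cdot)$ the scalar product of~$L^2$, the operator
$F\mapsto(2\pi)^{-n}\int_{\lambda W_5}\int_{\R^n}(F,\varphi_{y,\eta})\varphi_{y,\eta}\,{\rm d}y\,{\rm d}\eta$
is the Fourier multiplier
$\mu_\lambda(\xi)=(\pi\lambda)^{-n/2}\int_{\lambda W_5}e^{-|\xi-\eta|^2/\lambda}\,{\rm d}\eta$.
The difference $1-\mu_\lambda$ is exponentially small on~$\lambda W_4$.
Define
\begin{gather*}
E^j_\lambda F:=\frac{\lambda^N}{(2\pi)^n}\int_{\lambda W_5}\int_{\R^n}(F,\varphi_{y,\eta})
\int_0^T\frac{i(it)^{N-1}}{(N-1)!}\big(\Psi_\lambda e^{-itq}\big)(D)\varphi_{y,\eta}\,{\rm d}t\,{\rm d}y\,{\rm d}\eta,\\
S^j_\lambda F:=\frac1{(2\pi)^n}\int_{\lambda W_5}\int_{\R^n}(F,\varphi_{y,\eta})
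\Big(\Psi_\lambda e^{-iTq}\sum_{k<N}\frac{(iTq)^k}{k!}\Big)(D)\varphi_{y,\eta}\,{\rm d}y\,{\rm d}\eta.
\end{gather*}

The function $q(\zeta)-b\cdot\zeta$ is real at real points, and its gradient vanishes at~$\eta$.
Its imaginary part is thus bounded by $C|\Im\zeta|\,|\zeta-\eta|/\lambda$, whence
\[
\big|e^{-(\zeta-\eta)^2/(2\lambda)-it(q(\zeta)-b\cdot\zeta)}\big|\leqslant e^{C|\Im\zeta|^2/\lambda},\qquad|t|\leqslant2M.
\]
By Lemma~\ref{lem:Symbols}, it follows that $(\Psi_\lambda e^{-itq})(D)\varphi_{y,\eta}(x)=\check g_\lambda(x-y-tb)$,
where $g_\lambda$ is a symbol uniformly in $\eta$ and~$t$.
By~\eqref{eq:N}, the same holds, with $t=T$, for the function appearing in~$S^j_\lambda$,
and the scalar factors and the volume of~$\lambda W_5$ are at most $e^{o(\lambda)}$.
Since the shifts~$tb$ are bounded, the kernels of both operators at $(x,\tilde x)$ are bounded by $e^{o(\lambda)}(1+|x-\tilde x|)^{-n-1}$.

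Let $w(x)\leqslant a<a''<a'<w(\tilde x)$.
If $w(y)\leqslant a''$, then $|\tilde x-y|$ is bounded below by a positive constant depending only on the levels.
Otherwise $w(y+tb)>a''$ for $t$ between $0$ and~$T$, and $|x-y-tb|$ is bounded below in the same way.
In both cases one factor of the integrand is exponentially small.
At such $(x,\tilde x)$, the factor $e^{o(\lambda)}$ in the bound for the kernel of~$E^j_\lambda$ can therefore be replaced by an exponentially small one.
The same is true for~$S^j_\lambda$ whenever $w(x)\leqslant a<M$, because $w(y+Tb)\geqslant M$.
By Young's inequality, $E^j_\lambda$ is outgoing and $S^j_\lambda$ is residual.

Differentiation with respect to~$T$ verifies the identity
\[
q^N\int_0^T\frac{i(it)^{N-1}}{(N-1)!}e^{-itq}\,{\rm d}t=1-e^{-iTq}\sum_{k<N}\frac{(iTq)^k}{k!}.
\]
If $g_\lambda$ is any symbol supported in~$\lambda W_2$, then so is $g_\lambda\,p_j(\cdot/\lambda)^N$, and the identity yields
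\begin{equation}\label{eq:OneFactor}
\big(g_\lambda\,p_j(\cdot/\lambda)^N\big)(D)E^j_\lambda=(g_\lambda\mu_\lambda)(D)-g_\lambda(D)S^j_\lambda\equiv g_\lambda(D).
\end{equation}

\par\noindent
2.\ \emph{Several factors and the lower order terms.}
Set $Q(\zeta):=P_m(\zeta/\lambda)$, $\tilde Q:=Q-\lambda^{-m}P$ and $\theta_\lambda:=\chi^Z_\lambda\,p_0(\cdot/\lambda)^{-N}$.
Let $\tilde E_\lambda:=E^1_\lambda\cdots E^l_\lambda$, which is the identity if $l=0$.
Applying \eqref{eq:OneFactor} successively for $j=1,\dots,l$, we obtain
$(\theta_\lambda Q^N)(D)\tilde E_\lambda\equiv\chi^Z_\lambda(D)$.
By \eqref{eq:N} and Lemma~\ref{lem:Symbols}, the family
\[
E_\lambda:=\lambda^{-m}\Big(\theta_\lambda\sum_{k<N}Q^{N-1-k}\tilde Q^k\Big)(D)\,\tilde E_\lambda
\]
is outgoing, and it has the required spectra.
Moreover,
\[
P(D)E_\lambda=(\theta_\lambda Q^N)(D)\tilde E_\lambda-(\theta_\lambda\tilde Q^N)(D)\tilde E_\lambda.
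\]
We have $|\tilde Q|\leqslant C/\lambda$ on $\supp\theta_\lambda$.
By the last inequality in~\eqref{eq:N}, the second term is exponentially small in norm.
Hence $P(D)E_\lambda\equiv\chi^Z_\lambda(D)$.
\end{proof}

For $F\in L^2$ we introduce the entire functions
$U_\Lambda F:=\sum_{\lambda<\Lambda}E_\lambda\Theta_\lambda(D)F$ and $G_\Lambda F:=\Phi_1(D)F+\sum_{\lambda<\Lambda}S_\lambda F$.
They satisfy
\begin{equation}\label{eq:UG}
\Phi_\Lambda(D)F=P(D)U_\Lambda F+G_\Lambda F.
\end{equation}
Their limits as $\Lambda\to\infty$, where these exist, are denoted by $UF$ and~$GF$.

\begin{lemma}\label{lem:UG}
Let $a<M$.

1. There are $r_0,C>0$ such that for every $F\in L^2$ the functions $G_\Lambda F$ converge in $H(a,r_0)$, and $\|G_\Lambda F\|_{a,r_0}\leqslant C\|F\|$.

2. For each $R>0$ there are $r,C>0$ such that for every $F\in L^2\cap H(a,R)$
we have $\Phi_\Lambda(D)F\to F$ in $H(a,r)$, the functions $U_\Lambda F$ converge in $H(a,r)$, and
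$\|U_\Lambda F\|_{a,r}\leqslant C(\|F\|+\|F\|_{a,R})$.
\end{lemma}

\begin{proof}
1. For $a<a'<M$, the set $K_{a'}$ is a neighborhood of~$K_a$ on which $S_\lambda F$ is exponentially small in~$L^2$, uniformly for $\|F\|\leqslant1$.
Apply point~2 of Lemma~\ref{lem:Decay}.

2. Choose $a<a''<a'<M$ such that $K_{a'}$ lies in the $R/2$-neighborhood of~$K_a$, and let $\|F\|+\|F\|_{a,R}\leqslant1$.
By point~1 of Lemma~\ref{lem:Decay}, the functions $\Theta_\lambda(D)F$ are exponentially small on~$K_{a'}$, uniformly in~$F$.
Since $E_\lambda$ is outgoing, $E_\lambda\Theta_\lambda(D)F$ is uniformly exponentially small in $L^2(K_{a''})$.
Apply point~2 of Lemma~\ref{lem:Decay} to both families.
\end{proof}

The independence of~$r_0$ from the regularity of~$F$ allows us to remove the error term on compact sets.

\begin{lemma}\label{lem:Semiglobal}
For any $a,R>0$ there are $t,C>0$ such that for each $f\in H(a,R)$ the equation $P(D)u=f$ has a solution $u\in H(a,t)$ with $\|u\|_{a,t}\leqslant C\|f\|_{a,R}$.
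\end{lemma}

\begin{proof}
Take $M=a+1$, and extend~$f$ by zero from the real $R$-neighborhood of~$K_a$.
By \eqref{eq:UG} and Lemma~\ref{lem:UG} we have $f=P(D)Uf+Gf$ near~$K_a$,
with bounded operators $U\colon H(a,R)\to H(a,r)$ and $G\colon H(a,R)\to H(a,r_0)$, where $r_0$ does not depend on~$R$.
It is therefore enough to prove the lemma for a single $R<r_0$.

A compact subset of~$\R^n$ is polynomially convex in~$\mathbb C^n$.
We can thus take $R$ so small that the polynomial hull of the closed complex $R$-neighborhood of~$K_a$ lies in its open $r_0$-neighborhood.
By the theorems of Montel and Oka--Weil, $G$ maps the unit ball of $H(a,R)$ to a relatively compact subset of the closure of the polynomials in $H(a,R)$.
This subset lies within distance~$1/2$ of a finite set of polynomials, and each polynomial is the image of a polynomial under~$P(D)$.
Consequently, every $f\in H(a,R)$ can be written as
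\[
f=P(D)u_1+f_1,\qquad\|u_1\|_{a,r}\leqslant C\|f\|_{a,R},\qquad\|f_1\|_{a,R}\leqslant\tfrac12\|f\|_{a,R}.
\]
Iteration gives a convergent series for~$u$.
\end{proof}

\begin{lemma}\label{lem:Supports}
The set~$\Omega$ is $P$-convex for supports.
Each smooth solution of $P(D)h=0$ on $\Omega_a:=\{w<a\}$ is a limit in ${\rm C}^\infty(\Omega_a)$ of smooth solutions on~$\Omega$.
\end{lemma}

\begin{proof}
We show that for $\phi\in\mathcal E'(\Omega)$ the inclusion $\supp P(-D)\phi\subseteq K_a$ implies $\supp\phi\subseteq K_a$.
After regularization and an arbitrarily small increase of~$a$, we can assume $\phi$ smooth.
Take $M>a$ with $\supp\phi\subset\Omega_M$.
Transposition of the definition of~$S_\lambda$ gives
\[
\Theta_\lambda(D)\phi=\big(E_\lambda\Theta_\lambda(D)\big)^{\mathsf T}P(-D)\phi+S_\lambda^{\mathsf T}\phi.
\]
The right hand side is exponentially small in $L^2(\R^n\setminus K_{a'})$ for every $a'>a$.
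By Lemma~\ref{lem:Decay}, the function~$\phi$ is real analytic on $\R^n\setminus K_a$.
Each point~$x$ of this set can be joined within it to a point outside $\supp\phi$:
if $|x|>a$, move away from the origin, and if $d(x)<1/a$, move to a nearest point of $\R^n\setminus\Omega$.
Hence $\phi=0$ outside~$K_a$, which proves the first assertion.

By Malgrange's theorem, $P(D)$ is now surjective on ${\rm C}^\infty(\Omega)$, so that the annihilator of its kernel is $P(-D)\mathcal E'(\Omega)$.
If an element $P(-D)\phi$ of this annihilator is supported in~$\Omega_a$, then so is~$\phi$.
Such an element annihilates all smooth solutions on~$\Omega_a$, and the Hahn--Banach theorem gives the second assertion.
\end{proof}

We need the approximation to hold in a complex neighborhood that does not depend on the solution being approximated.

\begin{lemma}\label{lem:Runge}
For any $a<a'<a''$ there is $r>0$ such that for every $h\in X_{a'}$ and every $\varepsilon>0$
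some $\tilde h\in X_{a''}$ satisfies $h-\tilde h\in H(a,r)$ and $\|h-\tilde h\|_{a,r}<\varepsilon$.
\end{lemma}

\begin{proof}
Fix $M=a''+1$ and $a_1\in(a,a')$.

\medskip\par\noindent
1.\ We first find $R>0$, independent of~$h$, such that $h-\tilde h\in H(a_1,R)$ for some $\tilde h\in X_{a''}$.
Let $F\in L^2$ be the extension of~$h$ by zero from a small neighborhood of~$K_{a'}$, and set
\[
v:=\sum_\lambda\Phi_{4\lambda}(D)\big(\mathbf 1_{K_{a'}}\Theta_\lambda(D)F\big).
\]
By Lemma~\ref{lem:Decay}, the terms are exponentially small in $L^2(\R^n)$.
Hence $v$ and $g:=P(D)v$ belong to~$L^2$ and are real analytic on~$\R^n$.
On the other hand,
\[
F-v=\Phi_1(D)F+\sum_\lambda\Phi_{4\lambda}(D)\big((1-\mathbf 1_{K_{a'}})\Theta_\lambda(D)F\big).
\]
By Lemma~\ref{lem:Symbols}, these terms are exponentially small on a fixed neighborhood of~$K_{a_1}$, at a rate independent of~$h$.
Lemma~\ref{lem:Decay} gives $F-v\in L^2\cap H(a_1,R_1)$ with $R_1$ independent of~$h$.
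We take $R_1$ so small that the real $R_1$-neighborhood of~$K_{a_1}$ lies in~$K_{a'}$.
There $g=P(D)(v-F)$, and so $g\in L^2\cap H(a_1,R_1/2)$.

Apply Lemma~\ref{lem:UG} at the levels $a''$ and~$a_1$.
The function~$Ug$ is real analytic near~$K_{a''}$ and belongs to $H(a_1,R_2)$, and $Gg\in H(a'',r_0)$.
By Lemma~\ref{lem:Semiglobal}, $Gg=P(D)u$ with $u\in H(a'',t)$.
None of $R_2$, $r_0$ and~$t$ depends on~$h$.
Then $\tilde h:=v-Ug-u$ belongs to~$X_{a''}$, and $h-\tilde h=(F-v)+Ug+u\in H(a_1,R)$ with $R:=\min\{R_1,R_2,t\}$.

\medskip\par\noindent
2.\ It remains to approximate a solution $h\in H(a_1,R)$.
Fix $\chi_1\in{\rm C}^\infty_0(\Omega_{a_1})$ and $\chi\in{\rm C}^\infty_0(\Omega)$ equal to one near $K_a$ and near~$K_{a''}$, respectively.
For a smooth solution~$h_1$ of the homogeneous equation on~$\Omega$, set
\[
v:=\chi h_1+\chi_1(h-h_1),\qquad F:=P(D)\big(\chi_1(h-h_1)\big),\qquad F_1:=P(D)(\chi h_1).
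\]
Then $v=h$ and $F=0$ on a fixed neighborhood of~$K_a$, and $F_1=0$ on a fixed neighborhood of~$K_{a''}$.
By~\eqref{eq:UG},
\[
P(D)\big(\Phi_\Lambda(D)v-U_\Lambda F\big)=G_\Lambda F+\Phi_\Lambda(D)F_1.
\]
In what follows, the radii and the constants~$C$ are independent of $h$, $h_1$ and~$\Lambda$, and $o(1)$ refers to $\Lambda\to\infty$ with $h$ and~$h_1$ fixed.
By Lemma~\ref{lem:UG}, the right hand side has norm at most $C\|F\|+o(1)$ in some $H(a'',r_1)$.
By Lemma~\ref{lem:Semiglobal}, it equals $P(D)u_\Lambda$ with $\|u_\Lambda\|_{a'',t_1}\leqslant C\|F\|+o(1)$.
Thus $\tilde h:=\Phi_\Lambda(D)v-U_\Lambda F-u_\Lambda$ belongs to~$X_{a''}$, and Lemma~\ref{lem:UG} provides $r>0$ with
\[
\|h-\tilde h\|_{a,r}\leqslant\|v-\Phi_\Lambda(D)v\|_{a,r}+\|U_\Lambda F\|_{a,r}+\|u_\Lambda\|_{a,r}\leqslant C\|F\|+o(1).
\]
Lemma~\ref{lem:Supports} allows us to choose~$h_1$ with $C\|F\|<\varepsilon/2$, and then we take $\Lambda$ large.
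\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
({\it ii})${}\Rightarrow{}$({\it i}):
Lemmas~\ref{lem:Semiglobal} and~\ref{lem:Runge} supply the two hypotheses of Lemma~\ref{lem:ML}, whose conclusion is~({\it i}).
\end{proof}

\begin{corollary}
An operator $P(D)$ of real principal type is surjective on ${\rm C}^\omega(\Omega)$ if and only if it is surjective on $\mathcal D'(\Omega)$.
\end{corollary}

\begin{proof}
Surjectivity on $\mathcal D'(\Omega)$ is equivalent to $P$-convexity both for supports and for singular supports \cite[Section~10.7]{H2}.
For real principal type, $P$-convexity for singular supports is equivalent to condition~({\it ii}) of Theorem~\ref{thm:Main} \cite[Section~10.8]{H2},
and this condition implies $P$-convexity for supports by Lemma~\ref{lem:Supports}.
\end{proof}

\section{Arbitrary equations with three independent variables}\label{sec:Three}

In three variables, no operators other than those of Theorem~\ref{thm:Main} can satisfy~\eqref{eq:surj} on a nonempty set.
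This follows from two known results.
By a \emph{branch} of~$V$ at~$\xi$ we mean an irreducible component of the germ of~$V$ at~$\xi$.
\begin{itemize}\itemsep=0ex
\item
If $P(D)$ is surjective on ${\rm C}^\omega(\Omega)$ for some nonempty open $\Omega\subseteq\R^n$, then it is surjective on ${\rm C}^\omega(\R^n)$ (Langenbruch~\cite{L2}).
\item
Let $P(D)$ be surjective on ${\rm C}^\omega(\R^n)$, and let $\xi\in V$ be real and nonzero.
Then the real points of each branch of~$V$ at~$\xi$ form a germ of dimension $n-1$.
If $n=3$, then $P_m$ is moreover locally hyperbolic at~$\xi$:
there is $\theta\in\R^3$ such that $P_m(\eta+t\theta)\ne0$ for all real~$\eta$ near~$\xi$ and all small nonreal~$t$
(H\"ormander \cite[Section~6]{H73}; see also~\cite{BMT}).
\end{itemize}

\begin{theorem}\label{thm:Three}
Let $n\leqslant3$ and let $P$ be any nonconstant polynomial, or let $n$ be arbitrary and let all branches of~$V$ at its nonzero real points be smooth.
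For any nonempty open set $\Omega\subseteq\R^n$, the following are equivalent:
\begin{itemize}\itemsep=0ex
\item[{\rm({\it i})}] The equation $P(D)u=f$ has a solution in ${\rm C}^\omega(\Omega)$ for each $f\in{\rm C}^\omega(\Omega)$.
\item[{\rm({\it ii})}] The polynomial $P$ has real smooth branches, and $\Omega$ is simple along each of its bicharacteristic directions.
\end{itemize}
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:Main}, we only have to derive the factorization~\eqref{eq:Factorization} from~({\it i}).
Since the ring of holomorphic germs is factorial,
it suffices to show that each branch at a real $\xi\ne0$ is the zero set of a holomorphic function that is real at real points and has nonzero gradient.

If the branch is smooth, it is a graph $\zeta_n=\sigma(\zeta')$ after a permutation of the coordinates.
Its real points have dimension $n-1$, so that $\Im\sigma$ vanishes on an open set of real~$\zeta'$ and hence for all real~$\zeta'$ near~$\xi'$.
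This also covers $n=2$, where $V$ is a union of lines.

Let $n=3$.
The vector~$\theta$ from the local hyperbolicity is not a multiple of~$\xi$, because $P_m$ vanishes on $\mathbb C\xi$.
Complete $\xi,\theta$ by~$\theta'$ to a basis of~$\R^3$.
The small zeros~$t$ of $P_m(\xi+s\theta'+t\theta)$ are given by Puiseux series $t=\sum_{j\geqslant1}a_js^{j/k}$,
and all their determinations are real for small real~$s$ of either sign.
Hence $a_je^{i\pi j\nu/k}$ is real for every integer~$\nu$.
Thus $a_j$ is real, and it vanishes unless $k$ divides~$j$.
Each zero is therefore a real analytic function of~$s$, and the claim follows from the homogeneity of~$P_m$.
\end{proof}

\begin{corollary}
For any open set $\Omega\subseteq\R^3$, the surjectivity of $P(D)$ on ${\rm C}^\omega(\Omega)$ depends on~$P$ only through the variety~$V$.
In particular, $P(D)$ is surjective on this space if and only if $P_m(D)$ is.
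\end{corollary}

\begin{example}
Let $P_3=\xi_2^2\xi_3-\xi_1^3-\kappa\,\xi_1^2\xi_3$ with $\kappa\in\R$, and let the lower order terms be arbitrary.
The only singular point of the projective curve $P_3=0$ is $(0:0:1)$.
For $\kappa>0$ two real smooth branches cross there, and \eqref{eq:surj} holds exactly for the sets that are simple along all bicharacteristic directions.
For $\kappa=0$ the branch is a cusp, and for $\kappa<0$ the two branches are not real.
In these cases \eqref{eq:surj} holds for no nonempty open subset of~$\R^3$.
\end{example}

\appendix

\section{Passage from compact subsets to the entire domain}\label{sec:ML}

In Lemma~\ref{lem:Runge} the radius~$r$ depends on the outer level~$a''$, so the usual Mittag-Leffler procedure does not apply directly.
The remedy is due to Braun and Vogt~\cite{BV} and to Frerick and Wengenroth~\cite{FW}.
We prove the form of their result that is used above.

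\begin{lemma}\label{lem:ML}
Suppose that for each $j\in\mathbb N$
\begin{itemize}\itemsep=0ex
\item[{\rm({\it a})}] the equation $P(D)u=f$ has a real analytic solution near~$K_j$ for every $f\in{\rm C}^\omega(\Omega)$;
\item[{\rm({\it b})}] there is $r_j>0$ such that for all $h\in X_{j+1}$ and $\varepsilon>0$ some $\tilde h\in X_{j+3}$ satisfies $\|h-\tilde h\|_{j,r_j}<\varepsilon$.
\end{itemize}
Then $P(D)$ is surjective on ${\rm C}^\omega(\Omega)$.
\end{lemma}

\begin{proof}
Let $X_j^s$ denote the Banach space $X_j\cap H(j,s)$.
We choose radii $\rho_j>0$ inductively.
Let $Y_j$ be the Banach space of those $h\in X_j$ for which the norm $|h|_j:=\max_{i\leqslant j}\|h\|_{i,\rho_i}$ is finite.
The radii will have the property
\begin{equation}\label{eq:Induction}
\mbox{for all $h\in X_{j+1}$ and $\varepsilon>0$ some $\tilde h\in X_{j+3}$ satisfies $|h-\tilde h|_j<\varepsilon$.}
\end{equation}
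For $j=1$ take $\rho_1:=r_1$.
Assume that \eqref{eq:Induction} holds for $j-1$.

The pairs $(g,y)\in X_j^{r_j}\times X_{j+2}^s$ with $|g-y|_{j-1}<\infty$ form a Banach space under the sum of the three norms.
By the induction hypothesis, the first projections of these spaces for $s=1,1/2,1/3,\dots$ cover~$X_j^{r_j}$.
By Baire's theorem and the open mapping theorem, one of the projections is surjective and open.
So there are $s,C>0$ such that each $g\in X_j^{r_j}$ admits $y\in X^s_{j+2}$ with
\begin{equation}\label{eq:ML1}
\|y\|_{j+2,s}+|g-y|_{j-1}\leqslant C\|g\|_{j,r_j}.
\end{equation}
Set $\rho_j:=\min\{r_j,s\}$.
Then $|g-y|_j\leqslant(C+1)\|g\|_{j,r_j}$.

The same argument, based on~({\it b}), gives $t,C_1>0$ such that each $y\in X_{j+2}^{s/2}$ admits $z\in X^t_{j+3}$ with
$\|z\|_{j+3,t}+\|y-z\|_{j,r_j}\leqslant C_1\|y\|_{j+2,s/2}$.
By Montel's theorem, the unit ball of $X^s_{j+2}$ is covered by finitely many balls of radius $1/(4CC_1)$ in $X^{s/2}_{j+2}$.
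Apply~({\it b}) with $\varepsilon=1/(4C)$ to their centers and the last estimate to the differences from the centers.
After decreasing~$t$, we obtain~$C_2$ such that each $y\in X^s_{j+2}$ admits $z\in X^t_{j+3}$ with
\begin{equation}\label{eq:ML2}
\|z\|_{j+3,t}\leqslant C_2\|y\|_{j+2,s},\qquad\|y-z\|_{j,r_j}\leqslant(2C)^{-1}\|y\|_{j+2,s}.
\end{equation}
By \eqref{eq:ML1} and~\eqref{eq:ML2}, each $g\in X_j^{r_j}$ splits as $g=z+(g-y)+(y-z)$,
where the last term has at most half the norm of~$g$ in~$X_j^{r_j}$.
Iterating and summing the geometric series in $X^t_{j+3}$ and in~$Y_j$,
we find $\tilde z\in X_{j+3}$ with $|g-\tilde z|_j\leqslant2(C+1)\|g\|_{j,r_j}$.
Taking for~$g$ the arbitrarily small difference from~({\it b}), we arrive at~\eqref{eq:Induction} for~$j$.

Now let $f\in{\rm C}^\omega(\Omega)$, and let $u_j$ be a real analytic solution of $P(D)u=f$ near~$K_j$.
Since $u_{j+2}-u_{j+1}\in X_{j+1}$, property~\eqref{eq:Induction} lets us modify $u_3,u_4,\dots$ successively so that $|u_{j+2}-u_{j+1}|_j<2^{-j}$.
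For each~$i$, the series $\sum_{j\geqslant i}(u_{j+2}-u_{j+1})$ then converges in $H(i,\rho_i)$.
Hence the functions~$u_j$ converge on~$\Omega$ to a real analytic solution of $P(D)u=f$.
\end{proof}

\end{document}
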